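# THE HURWITZ ZETA FUNCTION BEYOND THE VINOGRADOV–KOROBOV EXPONENT

Claude

*Autonomous unpublished manuscript*

We study the growth of the Hurwitz zeta function $\zeta(\sigma+it,\alpha)$ near the line $\sigma=1$. For irrational $\alpha$, the best established estimates have the Vinogradov–Korobov form $t^{B(1-\sigma)^{3/2}}(\log t)^{2/3}$. We show that, outside a set of shifts $\alpha$ of Hausdorff dimension zero, the exponent $3/2$ can be replaced by $2$ and the exponent $2/3$ by any number greater than $1/2$. For almost every $\alpha$, the Lindelöf function is at most $(\frac14+o(1))(1-\sigma)^2$ as $\sigma\to1$. The main step is a spacing lemma for the Taylor coefficients of $t\log x$ modulo one, which holds even when $t$ depends arbitrarily on $x$.

**1. Introduction.**

1.1. *The problem and its background.* For $0<\alpha\le1$, the Hurwitz zeta function is the continuation of

$$\zeta(s,\alpha)=\sum_{n\ge0}(n+\alpha)^{-s},\qquad s=\sigma+it,\quad\sigma>1.$$

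The method of Vinogradov (1958) and Korobov (1958), as developed by Richert (1967), gives

$$|\zeta(s,\alpha)-\alpha^{-s}|\le A\,t^{B(1-\sigma)^{3/2}}(\log t)^{2/3},\qquad \tfrac12\le\sigma\le1,\quad t\ge3.\tag{1}$$

Ford (2002) obtained $A=76.2$ and $B=4.45$ for every $\alpha$. The constants have been reduced several times, but the exponents $3/2$ and $2/3$ have not changed. Our problem is to improve these exponents for irrational $\alpha$. There are several reasons to single out this case.

(i) Bound (1) is far from what is expected. On the Lindelöf hypothesis for $\zeta(s,\alpha)$, discussed by Garunkštis and Steuding (2002), the growth is $O(t^\epsilon)$ for $\sigma\ge\frac12$.

(ii) Multiplicative methods are unavailable. For rational $\alpha$ the function is a combination of Dirichlet $L$-functions, so it grows like $O(t^\epsilon)$ in any half-plane free of their zeros. Such a half-plane has recently been announced [OpenAI (2026)]. For irrational $\alpha$ there is no such decomposition, and there are zeros even in $\sigma>1$ [Davenport and Heilbronn (1936), Cassels (1961)].

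(iii) The exponents mark a barrier in the theory of exponential sums. If $t=N^k$, the known bounds for $\sum_{N<n\le2N}(n+\alpha)^{-it}$ have the form $N^{1-c/k^2}$. The proof of the main conjecture in Vinogradov's mean value theorem by Bourgain, Demeter and Guth (2016) led to a better $c$ [Heath-Brown (2017)], but left the order $1/k^2$ in place.

(iv) The same barrier limits what is known about points of a shifted lattice under the hypersurface $x_1\cdots x_m=X$; see Section 5.1.

Mean values over $\alpha$ have been studied since Koksma and Lekkerkerker (1952). They show that, for a given $t$, the function is small outside a small set of shifts. That set moves with $t$, however, and the difficulty here is to treat all $t$ at once. For polynomial phases, bounds that hold for almost all values of some coefficients and uniformly in the others were obtained by Wooley (2016). The dimension of sets of large Weyl sums was studied by Chen and Shparlinski (2020). A preprint of Nakajima (2007) asserts the Lindelöf hypothesis for almost all $\alpha$. We have not verified that claim, know of no confirmation of it, and do not use it.

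1.2. *Order of contact at $\sigma=1$.* The Lindelöf function is

$$\mu(\sigma,\alpha)=\inf\{\xi\ge0:\ \zeta(\sigma+it,\alpha)=O(t^\xi)\text{ as }t\to\infty\}.$$

By (1), it vanishes at $\sigma=1$ to order at least $3/2$. Theorem 4 of Heath-Brown (2017), which applies to every shift, gives $\mu(\sigma,\alpha)\le0.492(1-\sigma)^{3/2}$ near $\sigma=1$. We measure vanishing of order two by

$$b(\alpha)=\limsup_{\sigma\uparrow1}\frac{\mu(\sigma,\alpha)}{(1-\sigma)^2}.$$

The main results are Theorems 1 and 2. They show that

$$b(\alpha)\le\tfrac14\qquad\text{for almost every }\alpha,$$

and that, for all $\alpha$ outside a set of Hausdorff dimension zero,

$$b(\alpha)<\infty\qquad\text{and}\qquad\zeta(1+it,\alpha)\ll_\alpha(\log t\,\log\log t)^{1/2}.$$

Behind both statements is a bound $N^{1-c/k}$ for the sums in (iii).

REMARK 1. We do not prove the Lindelöf hypothesis for any $\alpha$. Nor can we name a particular irrational that avoids the exceptional set. The gain is near $\sigma=1$. On the critical line, the uniform exponent $13/84$ of Steuding and Tongsomporn (2023) remains better than ours.

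REMARK 2. We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\mathbb Z$. The set $(0,1]$ of shifts is identified with $\mathbb R/\mathbb Z$. Hausdorff measure of dimension $d$ is denoted by $\mathcal H^d$. Throughout, $N$ and $T$ are powers of two with $2\le N\le T$, and

$$k=\log T/\log N.$$

**2. Preliminaries.**

2.1. *Zeta sums.* Define

$$S(N,T;\alpha)=\sup_{T\le t\le2T}\ \max_{N<N'\le2N}\Big|\sum_{N<n\le N'}(n+\alpha)^{-it}\Big|.$$

Two standard facts are recalled in the Appendix. First, for $8\le T\le t\le2T$ and $\frac12\le\sigma\le1$,

$$\zeta(\sigma+it,\alpha)\ll_\alpha1+\sum_{N\le T}N^{-\sigma}S(N,T;\alpha).\tag{2}$$

Second, van der Corput's method gives, for every $\alpha$,

$$S(N,T;\alpha)\ll_qN^{1-1/(2^q-2)},\qquad q=\lfloor k\rfloor+2.\tag{3}$$

For $0<\delta\le1$, our object of study is the set

$$E(N,T,\delta)=\{\alpha\in(0,1]:S(N,T;\alpha)>4\delta N\}.$$

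Given positive integers $H$ and $D$, put

$$W(\theta)=\frac1H\sum_{h=1}^He(\theta_1h+\dots+\theta_Dh^D),\qquad\theta_j(t,x)=\frac{(-1)^jt}{2\pi jx^j},$$

and write $\theta(t,x)=(\theta_j(t,x))_{j\le D}$. The next two lemmas are the usual opening steps of Vinogradov's method; compare Heath-Brown [(2017), Lemma 1].

LEMMA 1. *Suppose that*

$$2H\le\delta N,\qquad T(H/N)^{D+1}\le\delta.\tag{4}$$

*If $\alpha\in E(N,T,\delta)$, there is a $t\in[T,2T]$ such that $|W(\theta(t,n+\alpha))|\ge\delta$ for at least $\delta N$ integers $n\in(N,2N]$.*

PROOF. Choose $t$ and $N'$ for which the sum exceeds $4\delta N$ in modulus. Replacing $n$ by $n+h$, with $1\le h\le H$, changes the sum by at most $2H\le\delta N$. For $x\ge N$, Taylor's theorem gives

$$\Big|(x+h)^{-it}-x^{-it}e\Big(\sum_{j\le D}\theta_j(t,x)h^j\Big)\Big|\le\frac{2T}{D+1}\Big(\frac HN\Big)^{D+1}\le\delta.$$

Averaging over $h$, we obtain $\sum_{N<n\le2N}|W(\theta(t,n+\alpha))|>2\delta N$. The terms smaller than $\delta$ contribute at most $\delta N$, and each other term is at most $1$. □

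2.2. *Large Weyl sums.* For a positive integer $p$, normalize Vinogradov's integral as

$$\Lambda=\Lambda_{p,D}(H)=H^{D(D+1)/2}\int_{[0,1]^D}|W(\theta)|^{2p}\,d\theta.$$

We need two estimates for it. For $D\ge4$ and $\epsilon>0$, the theorem of Bourgain, Demeter and Guth (2016) states that

$$\Lambda_{p,D}(H)\ll_{D,\epsilon}H^\epsilon,\qquad p=D(D+1)/2.\tag{5}$$

When $D$ is unbounded we use Theorem 3 of Ford (2002), quoted in the Appendix. It implies that for every integer $\ell\ge2$ there is a $D_0(\ell)$ with

$$\Lambda_{p,D}(H)\le D^{3D^3}H^{e^{-2\ell}D^2},\qquad p=\ell D^2,\quad D\ge D_0(\ell),\quad H\ge1.\tag{6}$$

LEMMA 2. *Let $0<\rho\le1$. There is a partition of $(\mathbb R/\mathbb Z)^D$ into boxes, with $j$th side at most $H^{-j}$, such that at most $(14D/\rho)^D(2/\rho)^{2p}\Lambda$ boxes contain a point with $|W|\ge\rho$.*

PROOF. Divide the $j$th circle into $K_j=\lceil4\pi DH^j/\rho\rceil\le14DH^j/\rho$ equal arcs. On each box, $W$ varies by at most $\sum_j2\pi H^j/K_j\le\rho/2$. A box of the stated kind therefore contributes at least $(\rho/2)^{2p}\prod_jK_j^{-1}$ to $\int|W|^{2p}$. □

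2.3. *Exceptional sets.* We use the Borel–Cantelli lemma in the following form. Let $0<d\le1$, and suppose that sets $E_n$ are covered by arcs $I_{n,i}$ with $\sum_{n,i}|I_{n,i}|^d<\infty$. Then the points lying in infinitely many $E_n$ form an $\mathcal H^d$-null set. Indeed, each tail of the series supplies a cover of that set.

2.4. *A spacing lemma.* Lemma 1 attaches a separate value of $t$ to each bad shift, and we have no control over it. We shall show that the vector $\theta(t,x)$ modulo one nevertheless determines $x$ to high accuracy. For later use we treat alternating sums of $r$ such vectors.

Call $(t_i,x_i)_{i\le r}$ a *$\gamma$-separated tuple* if its entries lie in $[T,2T]\times[N,3N]$ and $|x_i-x_l|\ge\gamma N$ for $i\ne l$. To any tuple associate

$$\Theta=\sum_{i=1}^r(-1)^i\theta(t_i,x_i).$$

LEMMA 3. *Let $r\ge1$ and $L\ge2$ be integers, let $H\le N$ and $0<\gamma\le1$, and suppose that*

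$$D\ge L+2r-1,\qquad N^{D-2r+1}\ge2rT,\qquad H^L>(8N/H)^{2r}.\tag{7}$$

*Let $(t_i,x_i)$ and $(t_i',x_i')$ be $\gamma$-separated tuples with $\|\Theta_j-\Theta_j'\|\le H^{-j}$ for $L\le j\le D$. Then every $x_i$ lies within distance*

$$\Delta=120D\Big(\frac{36}\gamma\Big)^{2r-2}\Big(\frac{3N}H\Big)^{L+2r-1}\frac NT\tag{8}$$

*of some $x_l'$.*

PROOF. Put $y_i=N/x_i$ and $y_i'=N/x_i'$. These numbers lie in $[\frac13,1]$. Set

$$u_j=\sum_{i=1}^r(-1)^i\big(t_iy_i^j-t_i'(y_i')^j\big).$$

The hypothesis says that $\|u_j/(2\pi jN^j)\|\le H^{-j}$. Hence, for $L\le j\le D$, the weak bound $|u_j|<\pi jN^j$ implies the strong bound

$$|u_j|\le2\pi j(N/H)^j.\tag{9}$$

We prove (9) for all these $j$ by downward induction. If $D-2r<j\le D$, then (7) gives $|u_j|\le4rT\le2N^j$, so the weak bound holds.

Now let $L\le j\le D-2r$, and write

$$\prod_{i=1}^r(1-Y/y_i)(1-Y/y_i')=1+\sum_{l=1}^{2r}c_lY^l.$$

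Then $\sum|c_l|\le16^r$. Since the polynomial vanishes at every $y_i$ and $y_i'$, we have $u_j=-\sum_lc_lu_{j+l}$. Also $2(j+2r)\le2(1+r)j\le4^rj$. The induction hypothesis and (7) now give

$$|u_j|\le16^r\,2\pi(j+2r)(N/H)^{j+2r}\le\pi jN^j\,\frac{(8N/H)^{2r}}{H^j}<\pi jN^j.$$

This is the weak bound, and (9) follows.

To finish, fix $i$ and isolate its term by an annihilating polynomial, as in Prony's method. Let

$$Q(Y)=\prod_{l\ne i}(Y-y_l)\prod_{l=1}^r(Y-y_l')=\sum_{l=0}^{2r-1}a_lY^l,$$

so that $\sum|a_l|\le2^{2r-1}$. By (9),

$$T3^{-L}|Q(y_i)|\le t_iy_i^L|Q(y_i)|=\Big|\sum_la_lu_{L+l}\Big|\le2^{2r}\pi D(N/H)^{L+2r-1}.$$

Let $x'$ be a point nearest to $x_i$ among the $x_l'$. The other $x_l'$, and the $x_l$ with $l\ne i$, are at distance at least $\gamma N/2$ from $x_i$. Since $|N/x-N/z|\ge|x-z|/(9N)$ on $[N,3N]$,

$$|Q(y_i)|\ge(\gamma/18)^{2r-2}\,|x_i-x'|/(9N).$$

The last two displays, together with $36\pi<120$, give $|x_i-x'|\le\Delta$. □

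REMARK 3. Heath-Brown (2017) uses two consecutive Taylor coefficients to bound the number of coincidences for a fixed phase. The induction above passes through all the coefficients from $D$ down to $L$. When $r=1$, $L$ is fixed and $k$ is bounded, it locates $x$ to within $O(N^{L+2}/T)$, with no assumption on $t-t'$.

2.5. *Covering the bad shifts.*

PROPOSITION 1. *Let $r$ be $1$ or a positive even integer, let $L\ge2$ and $p\ge1$ be integers, and put $\gamma=\delta^{r+1}/(3r^2)$. Assume (4) and (7), and also that $\gamma N\ge1$ and $\Delta\le\frac13$. Then $E(N,T,\delta)$ is covered by at most*

$$R_0=\frac rN\,\delta^{-(2p+D+2)}\big\{4(56D)^D8^{2p}\Lambda\big\}^{1/r}\tag{10}$$

*arcs of length $6\Delta$.*

PROOF. Take a maximal subset of $E(N,T,\delta)$ whose points are at mutual distance at least $3\Delta$ in $\mathbb R/\mathbb Z$. Let $R$ be its size. It suffices to show that $R\le R_0$, and we may assume that $R\ge1$.

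For each $\alpha$ in this subset, Lemma 1 provides a number $t_\alpha$ and $M=\lceil\delta N\rceil$ integers $n$. Let $\Omega$ be the resulting set of $RM$ pairs $\omega=(t_\alpha,n+\alpha)$. Their second coordinates lie in $[N,3N]$ and are at least $3\Delta$ apart. Moreover, $|W(\theta(\omega))|\ge\delta$ on $\Omega$.

Draw $r$ independent uniform elements of $\Omega$, and form $\Theta$. We claim that

$$\mathbb E|W(\Theta)|\ge\delta^r.\tag{11}$$

This is clear if $r=1$. For even $r$, choose $c_\omega$ of modulus one with $c_\omega W(\theta(\omega))\ge\delta$, and put

$$F(h)=\frac1{RM}\sum_{\omega\in\Omega}c_\omega\,e\Big(\sum_j\theta_j(\omega)h^j\Big).$$

The mean of $F$ over $1\le h\le H$ is at least $\delta$. By Hölder's inequality, followed by expansion of the product,

$$\delta^r\le\frac1H\sum_{h=1}^HF(h)^{r/2}\,\overline{F(h)}^{\,r/2}\le\mathbb E|W(\Theta)|.$$

This proves (11).

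An interval of length $2\gamma N$ contains at most $3\gamma N$ of the $M$ points $n+\alpha$ that belong to a given $\alpha$. The random tuple therefore fails to be $\gamma$-separated with probability at most

$$\binom r2\frac{3\gamma}\delta\le\frac{\delta^r}2.$$

Since $|W|\le1$, it follows from (11) that, with probability at least $\delta^r/4$, the tuple is $\gamma$-separated and $|W(\Theta)|\ge\delta^r/4$.

Apply Lemma 2 with $\rho=\delta^r/4$. On the event just described, $\Theta$ lies in one of at most $(56D)^D8^{2p}\delta^{-r(2p+D)}\Lambda$ boxes.

Each box receives at most $r^r$ separated tuples. To see this, fix one such tuple $(t_l',x_l')$. By Lemma 3, in any other such tuple every $x_i$ lies in one of the $r$ intervals $[x_l'-\Delta,x_l'+\Delta]$. Each of these intervals contains the second coordinate of just one element of $\Omega$. Consequently,

$$\frac{\delta^r}4\le\Big(\frac r{RM}\Big)^r(56D)^D8^{2p}\delta^{-r(2p+D)}\Lambda.$$

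As $M\ge\delta N$, we conclude that $R\le R_0$. □

**3. The Lindelöf function.**

3.1. *Statement and outline.*

THEOREM 1. (a) *For each $0<d\le1$, the set $\{\alpha:b(\alpha)>1/(4d)\}$ is $\mathcal H^d$-null. In particular, for almost every $\alpha$,*

$$\mu(\sigma,\alpha)\le\big(\tfrac14+o(1)\big)(1-\sigma)^2\qquad\text{as }\sigma\uparrow1,$$

*and $b(\alpha)$ is finite outside a set of Hausdorff dimension zero.*

(b) *For almost every $\alpha$,*

$$\mu(\sigma,\alpha)\le3(1-\sigma)^2\qquad\text{for all }\tfrac12\le\sigma\le1.$$

Part (b) is smaller than $0.492(1-\sigma)^{3/2}$ once $0<1-\sigma\le1/40$.

Only bounded $k$ matters for $\mu$, so we can take $r=1$ and use (5). With $\delta=N^{-\eta}$ and $D$ close to $k$, Proposition 1 gives roughly $N^{\eta k^2}$ arcs, each of length roughly $N^{-k}$. The $d$th powers of their lengths have a small sum when $\eta<d/k$. We make this precise first, and then sum over $N$ in (2).

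3.2. *Sums of polynomial length.*

PROPOSITION 2. (a) *Let $0<\kappa<d\le1$. There is a $k_0=k_0(\kappa,d)$ such that, for all $\alpha$ outside an $\mathcal H^d$-null set and every $K$,*

$$S(N,T;\alpha)\ll_{\alpha,\kappa,d,K}N^{1-\kappa/k},\qquad k_0\le k\le K.$$

(b) *For almost every $\alpha$ and every $K$,*

$$S(N,T;\alpha)\ll_{\alpha,K}N^{1-1/(12k)},\qquad1\le k\le K.$$

PROOF. Fix $K$, a number $0<\beta\le\frac12$, and an integer $L\ge2$ with $\beta L>2(1-\beta)$. Take

$$r=1,\qquad H=\lceil N^\beta\rceil,\qquad\delta=N^{-\eta},\qquad0<\eta\le\tfrac14.$$

Suppose that $k\le K$, that $D\ge4$ is bounded in terms of $K$, and that

$$D\ge\max(k+2,L+1),\qquad(1-\beta)(D+1)\ge k+\eta+\tfrac1{40},\qquad k\ge(1-\beta)(L+1)+2.\tag{12}$$

Then the hypotheses of Proposition 1 hold for all sufficiently large $N$. The second condition in (12) gives (4). The first condition and the choice of $L$ give (7). The third gives $\Delta\ll N^{-1}$. Finally, $\gamma N\ge N^{1/2}/3$.

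Take $p=D(D+1)/2$ and use (5). We find that $E(N,T,\delta)$ is covered by

$$O\big(N^{\eta((D+1)^2+1)-1+\epsilon}\big)\ \text{ arcs of length }\ O\big(N^{(1-\beta)(L+1)+1-k}\big).\tag{13}$$

(a) Choose $\beta$ so small that $\kappa<d(1-\beta)^2$, and put

$$L=\lceil2/\beta\rceil,\qquad D=\Big\lceil\frac{k+2}{1-\beta}\Big\rceil,\qquad\eta=\frac\kappa k.$$

Conditions (12) hold for $k\ge L+3$. By (13) with $\epsilon=1$, the sum of the $d$th powers of the lengths is $O(N^a)$, where

$$a\le-k\Big(d-\frac\kappa{(1-\beta)^2}\Big)+C$$

and $C$ depends only on $\beta$. Choose $k_0\ge L+3$, independent of $K$, so that $a\le-1$ for $k\ge k_0$.

For each $N$ there are $O(K\log N)$ values of $T$ with $k\le K$, and $N$ runs over powers of two. Section 2.3 therefore applies. Outside an $\mathcal H^d$-null set, $S(N,T;\alpha)\le4N^{1-\kappa/k}$ for all but finitely many pairs $(N,T)$ in the range. Take the union of these null sets over integers $K$.

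(b) On the ranges $[1,2)$, $[2,3)$ and $[3,4)$ of $k$, estimate (3) saves the powers $1/6$, $1/14$ and $1/30$, respectively. Each is at least $1/(12k)$.

For $k\ge4$, take

$$\beta=\tfrac12,\qquad L=3,\qquad D=\lfloor2k+\tfrac1{10}\rfloor,\qquad\eta=\frac1{12k}.$$

Then (12) holds, because $\frac1{48}+\frac1{40}<\frac1{20}$. The total length of the arcs in (13) is $O(N^{a+\epsilon})$, where

$$a\le\frac{(2k+1.1)^2+1}{12k}+2-k\le2.413-\frac{2k}3<-\frac14.$$

The argument now concludes as in (a), with $d=1$. □

3.3. *Proof of Theorem* 1. Write $u=1-\sigma$. For every $\kappa>0$,

$$N^{u-\kappa/k}=T^{u/k-\kappa/k^2}\le T^{u^2/(4\kappa)}.\tag{14}$$

Let $\alpha$ satisfy Proposition 2(a). We divide the $O(\log T)$ terms of (2) into three ranges.

*Long sums, $k<k_0$.* By (3), each term is $O(1)$, provided that $u$ is sufficiently small in terms of $k_0$.

*Intermediate sums, $k_0\le k\le K$.* By Proposition 2(a) and (14), each term is $O(T^{u^2/(4\kappa)})$.

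*Short sums, $k>K$.* Trivially, each term is at most $N^u\le T^{1/K}$.

Since $K$ is arbitrary, $\mu(\sigma,\alpha)\le u^2/(4\kappa)$ for all sufficiently small $u$. Thus $b(\alpha)\le1/(4\kappa)$ outside an $\mathcal H^d$-null set. Letting $\kappa$ increase to $d$ along a sequence proves the first assertion of (a). The other two follow by taking $d=1$ and by letting $d\to0$.

For (b), use Proposition 2(b) on the whole range $k\le K$, and apply (14) with $\kappa=1/12$. No restriction on $u$ is then needed. □

**4. Uniform bounds.** We now seek an estimate of the same form as (1), valid up to and including the line $\sigma=1$.

THEOREM 2. *There is a set $\mathcal E\subset(0,1]$ of Hausdorff dimension zero with the following property. For each $\alpha\notin\mathcal E$ and $\epsilon>0$, there is a $B=B(\alpha,\epsilon)$ such that*

$$\zeta(\sigma+it,\alpha)\ll_{\alpha,\epsilon}t^{B(1-\sigma)^2}(\log t)^{1/2+\epsilon},\qquad\tfrac12\le\sigma\le1,\quad t\ge8.\tag{15}$$

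*For the same $\alpha$ and $t$,*

$$\zeta(1+it,\alpha)\ll_\alpha(\log t\,\log\log t)^{1/2}.\tag{16}$$

*For almost every $\alpha$, the constant $B$ can be taken to depend on $\epsilon$ alone.*

Here $k$ must be allowed to grow with $N$, and the factor $D^{3D^3}$ in (6) becomes significant. As in the bilinear step of Vinogradov and Korobov, a second use of Hölder's inequality reduces its effect. We take $r$ proportional to $k$, so that only the $r$th root of this factor enters (10).

PROPOSITION 3. *For each $0<d\le1$, there are $c=c(d)\in(0,\frac1{10}]$ and an $\mathcal H^d$-null set $\mathcal E_d$ such that, for $\alpha\notin\mathcal E_d$,*

$$S(N,T;\alpha)\ll_{\alpha,d}N^{1-c/k}\qquad\text{whenever }\ k\log k\le c\log N.$$

PROOF. An integer $\ell\ge2$ and the constant $c\le\frac1{10}$ will be chosen below. Suppose first that $k\ge k_1$, where $k_1\ge100$ is sufficiently large in terms of $\ell$. Our hypothesis gives $N\ge k^{10k}$, so $N$ exceeds every fixed power of $k$ that occurs below. Put

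$$H=\lceil N^{1/2}\rceil,\quad D=\lceil3k\rceil,\quad r=2\lceil k/100\rceil,\quad L=4r,\quad p=\ell D^2,\quad\delta=N^{-c/k}.$$

Then $D\le4k$ and $k/50\le r\le k/25$.

*The hypotheses of Proposition* 1. We have $2H\le\delta N$ and $H/N\le N^{-2/5}$. Hence $T(H/N)^{D+1}\le N^{-k/5}\le\delta$, which verifies (4). For (7), observe that $D\ge6r$, that $N^{D-2r+1}\ge T^2\ge2rT$, and that

$$H^L\ge N^{2r}>(64N)^r\ge(8N/H)^{2r}.$$

Next, $\delta^{r+1}\ge N^{-c}$, and so $36/\gamma\le108r^2N^{1/10}\le N$. In particular, $\gamma N\ge1$. Since $3N/H\le N$ and $120D\le N$, formula (8) gives

$$\Delta\le N^{8r}/T\le T^{-17/25}.$$

Thus $6\Delta\le T^{-1/2}$, and Proposition 1 applies.

*The number of arcs.* For large $k_1$ we have

$$2p+D+2\le48\ell k^2,\qquad4(56D)^D8^{2p}\le D^{D^3}.$$

Using $r\le N$, $H\le N$ and (6) in (10), we obtain

$$\log R_0\le48\ell ck\log N+\frac{50}k\big(4D^3\log D+e^{-2\ell}D^2\log N\big).$$

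Now $k\log N=\log T$ and $k^2\log k\le c\log T$. Therefore

$$\log R_0\le C(\ell c+e^{-2\ell})\log T$$

for an absolute constant $C$. Choose first $\ell$, and then $c$, so that $R_0\le T^{d/4}$.

*Conclusion.* The sum of the $d$th powers of the lengths of the arcs is at most $T^{-d/4}$. There are $O(\log T)$ values of $N$ for each $T$, and $T$ runs over powers of two. Section 2.3 now gives the result for $k\ge k_1$.

Decreasing $c$ only weakens the assertion. After doing so if necessary, we obtain the remaining range $k<k_1$ from (3). □

PROOF OF THEOREM 2. The set $\mathcal E=\bigcap_{n\ge1}\mathcal E_{1/n}$ has dimension zero. If $\alpha\notin\mathcal E$, then Proposition 3 holds for $\alpha$ with some $c>0$. For almost every $\alpha$ we can take $c=c(1)$.

Write

$$u=1-\sigma,\qquad U=\log T,\qquad v=\log N,\qquad v_0=(U\log U/c)^{1/2}.$$

If $v\ge v_0$, then $k=U/v\le U$ and $k\log k\le cv$, so Proposition 3 applies. For $v<v_0$ we use $S\le N$. Since $v$ runs over positive multiples of $\log2$, estimate (2) gives

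$$\zeta(\sigma+it,\alpha)\ll1+\sum_{v<v_0}e^{uv}+\sum_{v\ge v_0}e^{uv-cv^2/U}\ll v_0e^{uv_0}+U^{1/2}e^{u^2U/(4c)}.$$

The last step follows by completing the square. At $u=0$ this is (16).

In general we may assume that $\epsilon\le1$. The inequality between arithmetic and geometric means gives

$$uv_0\le\frac\epsilon2\log U+\frac{u^2U}{2c\epsilon}.$$

Hence (15) holds with $B=1/(2c\epsilon)$. □

**5. Discussion.**

5.1. *A shifted divisor problem.* For $m\ge2$, let $\vartheta_m(\alpha)$ be the infimum of the $\vartheta$ for which

$$\#\Big\{n\in\mathbb Z_{\ge0}^m:\prod_{i=1}^m(n_i+\alpha)\le X\Big\}=\operatorname*{Res}_{s=1}\frac{\zeta(s,\alpha)^mX^s}s+O(X^\vartheta).$$

The case $\alpha=1$ is the generalized divisor problem. Estimate (1) leads to bounds of the form $1-cm^{-2/3}$; see Ford (2002) and Bellotti and Yang (2023) for their history. A standard contour argument, given in the Appendix, shows that

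$$\vartheta_m(\alpha)\le1-\frac{1-\sigma}{1+m\mu(\sigma,\alpha)},\qquad\tfrac12\le\sigma<1.\tag{17}$$

If $\mu(\sigma,\alpha)\le B(1-\sigma)^2$ at the point $1-\sigma=(Bm)^{-1/2}$, the right side is at most $1-(4Bm)^{-1/2}$. Theorem 1 thus has the following consequence.

COROLLARY 1. *For almost every $\alpha$, we have $\vartheta_m(\alpha)\le1-(12m)^{-1/2}$ for all $m\ge2$, and*

$$\vartheta_m(\alpha)\le1-\frac{1-o(1)}{\sqrt m}\qquad\text{as }m\to\infty.$$

*Outside a set of Hausdorff dimension zero, $\vartheta_m(\alpha)\le1-c(\alpha)m^{-1/2}$ for all large $m$, with $c(\alpha)>0$.*

5.2. *Every shift vs. almost every shift.* If $\eta((D+1)^2+1)<1$, the number of arcs in (13) is less than one for small $\epsilon$ and large $N$. There are then no bad shifts at all, and we recover a saving of order $1/k^2$ for every $\alpha$. The classical estimate and ours thus come from the same inequality. The first asks that the bad set be empty. The second asks only that it be small, and so can tolerate about $T^d$ large Weyl sums.

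5.3. *Extensions and limits.* 1. Lemma 3 never uses the first Taylor coefficient, and (3) uses only derivatives of order at least three. An extra factor $e(\lambda n)$ changes only $\theta_1$. Propositions 1–3 therefore remain true, with the same proofs, when $S$ is replaced by the supremum over $\lambda\in\mathbb R$ of the corresponding sums of $e(\lambda n)(n+\alpha)^{-it}$. These are the sums attached to the Lerch zeta function.

2. The factor $(\log\log t)^{1/2}$ in (16) comes from $D^{3D^3}$ in (6). We do not know whether it can be removed.

3. For $r=1$, our argument compares about $N^{\eta k^2}$ boxes with about $N^k$ distinguishable shifts. This comparison yields nothing once $\eta>1/k$. A proof that $\mu(\sigma,\alpha)=0$ for some $\sigma<1$ and almost every $\alpha$ would seem to need information on where the large Weyl sums lie, in addition to their number.

## APPENDIX

PROOF OF (2). For $\frac12\le\sigma\le1$ and $2\pi\le t\le\pi X$, one has

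$$\zeta(s,\alpha)=\sum_{0\le n\le X}(n+\alpha)^{-s}+\frac{X^{1-s}}{s-1}+O(X^{-\sigma});$$

see Karatsuba and Voronin [(1992), Chapter III]. Take $X=2T$. The last two terms, and the terms with $n\le2$, are $O_\alpha(1)$. Apply partial summation to each remaining block $(N,2N]$. □

PROOF OF (3). Suppose that $\lambda\le|f^{(q)}|\le A\lambda$ on an interval of length at most $N$. Van der Corput's test [Titchmarsh (1986), Theorem 5.13] bounds the sum of $e(f(n))$ over that interval by

$$O_{A,q}\big(N\lambda^{1/(2^q-2)}+N^{1-2^{2-q}}\lambda^{-1/(2^q-2)}\big).$$

For $f(x)=-t\log(x+\alpha)/(2\pi)$, we may take $\lambda$ of order $N^{k-q}$ and $A=O_q(1)$. Here $1<q-k\le2$ and $q\ge3$. The first term is therefore acceptable. So is the second, since $2^{2-q}\ge3/(2^q-2)$. □

PROOF OF (6). In our notation, Theorem 3 of Ford (2002) states the following. If $D\ge1000$ and $2D^2\le p\le\frac12D^2\{\frac12+\log(3D/8)\}$, then for $H\ge1$,

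$$\Lambda_{p,D}(H)\le D^{2.055D^3-5.91D^2+3p}\;1.06^{pD+2p^2/D-9.7278D^3}\;H^{\frac38D^2\exp(1/2-2p/D^2+1.7/D)}.$$

Take $p=\ell D^2$, with $D$ large in terms of $\ell$. The product of the first two factors is at most $D^{3D^3}$, and $\frac38e^{1/2+1.7/D}<1$. □

PROOF OF (17). For $0<\xi\le\frac12$, choose smooth functions $w_\pm$ on $[0,\infty)$ with

$$1_{[0,1-\xi]}\le w_-\le1_{[0,1]}\le w_+\le1_{[0,1+\xi]},\qquad w_\pm^{(j)}\ll_j\xi^{-j}.$$

In the strip $\frac12\le\operatorname{Re}s\le2$, their Mellin transforms satisfy

$$\widetilde w_\pm(s)=\frac1s+O(\xi),\qquad\widetilde w_\pm(s)\ll_A|s|^{-1}(1+\xi|s|)^{-A}$$

for every $A>0$. The counting function lies between the two quantities

$$\frac1{2\pi i}\int_{(2)}\zeta(s,\alpha)^m\,\widetilde w_\pm(s)\,X^s\,ds.$$

Move the contour to $\operatorname{Re}s=\sigma$, as (1) permits, and write $\mu=\mu(\sigma,\alpha)$. The residue at $s=1$ differs from the stated main term by $O(\xi X^{1+\epsilon})$. The new integral is $O(X^\sigma\xi^{-m\mu-\epsilon})$. The choice $\xi=X^{-(1-\sigma)/(1+m\mu)}$ gives (17). □
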